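\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Triangles in three-colourings of the plane]{Triangles which occur monochromatically in every three-colouring of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A long-standing conjecture of Euclidean Ramsey theory, recorded by R. L. Graham, asserts that for every triangle there is a three-colouring of the plane with no monochromatic congruent copy of that triangle. We disprove it: the triangle with vertices $(0,0)$, $(1,0)$ and $(n,n)$ is a counterexample for every sufficiently large integer $n$. No regularity of the colour classes is assumed. Following an idea of I. D. Morris we replace a colouring by an invariant measure and study its weak-* limits under rescaling, here at the scale of the short side and at the scale of the long sides simultaneously. A rigidity theorem from OpenAI's work on the chromatic number of the plane shows that these limits determine the two-point statistics of the colouring. They need not determine the three-point statistics, but Bessel's inequality bounds the discrepancy with exactly the constant which three colours require.

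Key words and phrases: Euclidean Ramsey theory, monochromatic triangles, invariant random colourings. MSC Primary 05D10, Secondary 37A15, 52C10.
\end{abstract}
\maketitle

\section{Introduction and main results}

We identify the plane with $\mathbb{C}$, and by a \emph{triangle} we mean a set of three non-collinear points. A colouring of the plane \emph{avoids} a triangle $T$ if no set congruent to $T$ is monochromatic, mirror images being counted as congruent. Let $\chi(T)$ be the least number of colours in a colouring which avoids $T$. Since seven colours suffice to avoid a single distance we always have $2\leq\chi(T)\leq 7$. The subject of this article is the following conjecture, which appears as Conjecture 11.1.3 in the survey of R. L. Graham \cite{Gr}:

\begin{conjecture}\label{conj}
Every triangle $T$ satisfies $\chi(T)\leq 3$.
\end{conjecture}

Questions of this type originate with Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer and Straus \cite{E1,E3}, who observed that alternating stripes of two colours avoid an equilateral triangle, and proved $\chi(T)\geq 3$ for several families of other triangles. L. Shader \cite{Sha} obtained the same bound for all right triangles. Two-colourings with polygonal classes were analysed by Jel\'{\i}nek, Kyn\v{c}l, Stola\v{r} and Valla \cite{JKSV}, and measurable two-colourings were treated using Bessel functions by I. Shkredov \cite{Shk}. In the direction of Conjecture \ref{conj}, O. Aichholzer and D. Perz \cite{AP} showed that three colours suffice for triangles which are not far from equilateral and that six suffice for most others; further colourings were found by computer search in \cite{MZKSP}. In three-dimensional space, M. B\'ona and G. T\'oth \cite{BT} showed that three colours cannot avoid a right triangle. In the plane we know of no triangle which has previously been shown to need more than three colours, even when the colour classes are required to be measurable.

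We prove that Conjecture \ref{conj} is false:

\begin{theorem}\label{main}
There exists $\varepsilon>0$ with the following property. If $z$ is an algebraic number with $|z|>1/\varepsilon$ and $|\arg z-\pi/4|<\varepsilon$, then every colouring of the plane with three colours contains a monochromatic congruent copy of the triangle $\{0,1,z\}$.
\end{theorem}

The number $\chi(T)$ is unchanged when $T$ is dilated, and the space of all three-colourings is compact in the product topology. We therefore have:

\begin{corollary}
Let $T$ be the triangle with vertices $(0,0)$, $(1,0)$ and $(n,n)$, where $n$ is a sufficiently large integer. Then every three-colouring of the plane contains a monochromatic congruent copy of $tT$ for every $t>0$. Moreover there is a finite subset of the plane every three-colouring of which contains a monochromatic congruent copy of $T$.
\end{corollary}

Our starting point is the proof given by I. D. Morris \cite{Mo} of the theorem of Furstenberg, Katznelson and Weiss \cite{FKW} that a planar set of positive density realises all large distances. Morris replaces the set by an invariant measure on a compact space of functions. The ergodic theorem shows that a typical function, viewed from further and further away, converges weak-* to its mean. The curvature of the circle, exploited as in the work of J. Bourgain \cite{Bo} and B. Bukh \cite{Bu}, shows that the number of pairs at a given distance depends only on such a weak-* limit. We apply this idea to colourings which avoid a sequence of ever thinner triangles. There are now two limits to consider, one at the scale of the short side and one at the scale of the long sides. Since the colouring may vary with the triangle, neither limit is automatically constant, and most of our work consists in showing that the absence of monochromatic triangles forces both to be so.

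Two obstacles arise which are absent from \cite{Mo}. The first is that the number of copies of a rigid triangle is not weak-* continuous: three plane waves of arbitrarily high frequency can have constant product on all rotated and translated copies of the triangle. We do not remove this defect, but bound it using the fact that each side of a scalene triangle belongs to four congruent copies of that triangle. The second is that our colour classes need not be measurable. For this we import the following theorem from OpenAI's proof that the plane is not five-colourable \cite[Theorem 2.3]{OAI}, in the form in which it is quoted by S. Li and Y. Su \cite{LS}. Let $E\subset\mathbb{C}$ be the field of algebraic numbers, let $K:=\{u\in E\colon |u|=1\}$, and let $\widehat{E}$ be the compact dual of the discrete additive group $E$. Multiplication induces an action of $K$ on $\widehat{E}$. Let $C\subset\widehat{E}$ be the $\sigma$-compact set of characters of the form $x\mapsto e^{i\xi\cdot x}$, where $\xi\in\mathbb{C}$ and the dot denotes the real scalar product.

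\begin{theorem}[OpenAI]\label{rigid}
Every $K$-invariant Borel probability measure on $\widehat{E}$ which gives measure zero to $C$ is the Haar measure of $\widehat{E}$.
\end{theorem}

The passage to an invariant random colouring of $E$ is also taken from \cite{OAI}; see \cite{KKV,LS} for other applications. Theorem \ref{rigid} is the only reason why $z$ is required to be algebraic. Our argument is by compactness and gives no explicit value of $\varepsilon$.

\section{Dynamical formulation and technical results}\label{dyn}

We suppose from now on that Theorem \ref{main} is false. Then there are $z_n\in E$ with
\[R_n:=|z_n|\to\infty,\qquad z_n/R_n\to\zeta:=e^{i\pi/4},\]
such that each triangle $\{0,1,z_n\}$ is avoided by some three-colouring. We take the colours to be the cube roots of unity. Let $X_n$ be the set of all three-colourings of $E$ which avoid $\{0,1,z_n\}$. It is a nonempty compact metrisable space, on which the group $G$ of isometries $x\mapsto ux+y$ and $x\mapsto u\bar{x}+y$, with $u\in K$ and $y\in E$, acts by homeomorphisms. This group is solvable and hence amenable, so $X_n$ carries a $G$-invariant Borel probability measure $\mu_n$.

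To pass to the limit at all scales at once we fix a non-principal ultrafilter on $\mathbb{N}$. All limits in $n$ are taken along it, and an inequality between sequences is understood to hold for a set of indices belonging to it. Let $(X,\mu)$ be the ultraproduct of the spaces $(X_n,\mu_n)$, equipped with Loeb measure \cite{Lo,ES}. Every uniformly bounded sequence of measurable functions $f_n$ on $X_n$ has a limit $f\in L^\infty(X)$ with $\int f=\lim\int f_n$, and every element of $L^\infty(X)$ is such a limit. Unmarked integrals, norms and inner products will be those of $L^2(X)$ or $L^2(X_n)$.

The group $\mathbf{G}:=G^{\mathbb{N}}$ acts termwise on $\mathbf{E}:=E^{\mathbb{N}}$, and acts on $X$ preserving $\mu$. We regard $E$ as the set of constant sequences in $\mathbf{E}$, and write $z:=(z_n)$ and $R:=(R_n)$. Let $\mathcal{T}_x$ be the unitary operator induced by translation by $x\in\mathbf{E}$. We call $f\in L^\infty(X)$ \emph{radial} if it is fixed by every element of $\mathbf{G}$ which fixes $0$, and we then write $f[x]:=\mathcal{T}_xf$. The same terminology applies on each $X_n$. An element $\gamma\in\mathbf{G}$ carries $f[x]$ to $f[\gamma x]$, so that
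\begin{equation}\label{inv}
\int f_1[x_1]\cdots f_k[x_k]=\int f_1[\gamma x_1]\cdots f_k[\gamma x_k]
\end{equation}
for all radial $f_1,\ldots,f_k$. The basic example is the function $w$ which records the colour of the origin, for which $w[x]$ is the colour of $x$. For radial $f,g,h$ we define
\[\Lambda(f,g,h):=\int f[0]\,g[1]\,h[z].\]
If $a,b,c$ are cube roots of unity then $1+2\Re(a\bar b+a\bar c+b\bar c+abc)$ equals $9$ when $a=b=c$ and vanishes otherwise. Our hypothesis therefore gives
\begin{equation}\label{count}
1+2\Re\Big(\langle w[1],w\rangle+\langle w[z],w\rangle+\langle w[z],w[1]\rangle+\Lambda(w,w,w)\Big)=0.
\end{equation}

By a \emph{scale} we mean one of the subgroups
\[O(\ell):=\{y\in\mathbf{E}\colon\lim|y_n|/\ell_n<\infty\},\qquad o(\ell):=\{y\in\mathbf{E}\colon\lim|y_n|/\ell_n=0\},\]
where $\ell$ is a sequence of positive numbers. For a scale $I$ let $P_I$ be the orthogonal projection onto the functions fixed by $\mathcal{T}_y$ for all $y\in I$. It is a conditional expectation, and by the mean ergodic theorem of Alaoglu and Birkhoff $P_If$ lies in the closed convex hull of $\{\mathcal{T}_yf\colon y\in I\}$. Since $I$ is normal in $\mathbf{G}$, the operator $P_I$ commutes with $\mathbf{G}$ and so preserves radial functions. The two limits described in the introduction are represented by
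\[W:=P_{o(1)}w,\qquad m:=P_{o(R)}w.\]
Our first result is the form which Morris' zooming-out argument takes in this setting.

\begin{theorem}\label{zoom}
Let $I$ be a scale and let $f$ be a radial function with $P_If=0$. For every $\delta>0$ there exists $s\in I$ with nonzero terms such that $|\langle f[y],f\rangle|\leq\delta$ whenever $|y|\geq|s|$. Consequently, for arbitrary radial $f,g$,
\begin{equation}\label{pair}
\int f[x]\,g[y]=\int (P_If)[x]\,(P_Ig)[y]\qquad\text{whenever }x-y\notin I.
\end{equation}
\end{theorem}

We will also need two numerical inequalities. The first is the familiar spectral bound for the unit distance graph, as in \cite{OV}. The second concerns the average $A_yf:=\frac14\sum_{j=0}^3f[i^jy]$ over the vertices of a square.

\begin{proposition}\label{num}
If $f$ is radial and $y\in\mathbf{E}$ has nonzero terms, then $\langle f[y],f\rangle$ is real and
\[\langle f[y],f\rangle\geq-0.41\|f\|^2,\qquad \|A_yf\|^2\leq\langle f[y],f\rangle+0.74\|f\|^2.\]
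\end{proposition}

The two main estimates are as follows. One bounds the part of the triangle count which $W$ and $m$ do not see, and the other shows that any non-constant structure in $W$ creates more monochromatic triangles than this part can cancel.

\begin{theorem}\label{high}
We have $2\left|\Lambda(w,w,w)-\Lambda(W,W,m)\right|\leq 1-\|W\|^2$.
\end{theorem}

\begin{theorem}\label{low}
The quantity
\[D:=\|W\|^2+2\langle W[1],W\rangle+4\langle m[z],m\rangle+2\Re\Lambda(W,W,m)\]
satisfies $D\geq0.03\|W\|^2$.
\end{theorem}

\begin{proof}[Derivation of Theorem \ref{main}]
By \eqref{pair} and the relation $m[1]=m$, the three inner products in \eqref{count} are equal to $\langle W[1],W\rangle$, $\langle m[z],m\rangle$ and $\langle m[z],m\rangle$. Thus \eqref{count} and Theorem \ref{high} give $D\leq0$, and Theorem \ref{low} gives $W=0$. By \eqref{pair} the unit vectors $w[x]$ and $w[y]$ are then orthogonal whenever $x-y\notin o(1)$, and \eqref{count} reduces to $\Re\Lambda(w,w,w)=-\frac12$.

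Put $d:=1-z-\bar z$ and $S_j:=w[z+jd]+w[\bar z+jd]$ for $0\leq j\leq3$. The eight points involved form a ladder with four rungs, and their mutual distances tend to infinity. The four points which occur in $S:=S_0+S_1$ are $z$, $\bar z$, $1-\bar z$ and $1-z$, each of which forms a copy of our triangle together with $0$ and $1$. Hence by \eqref{inv}
\[\left\|2w[0]w[1]+\overline{S}\right\|^2=4+4+16\Re\Lambda(w,w,w)=0.\]
So $|S_0+S_1|=2$ almost everywhere, and by translation $|S_j+S_{j+1}|=2$ almost everywhere for $j=0,1,2$.

A sum of four cube roots of unity has modulus $4$, $\sqrt7$, $2$ or $1$, and the modulus is $2$ only when two values occur twice each. It follows that if the ends of one rung have different colours then the next rung carries the same two colours. On the event $w[z]\neq w[\bar z]$ we therefore have $S_0=S_1=S_2=S_3$ and $|S_0|=1$. This event has probability $\frac23$, because $\Re(w[z]\overline{w[\bar z]})$ has mean zero and equals $-\frac12$ on the event and $1$ off it. Orthogonality now gives
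\[8=\|S_0+S_1+S_2+S_3\|^2\geq\tfrac23\cdot16,\]
which is the required contradiction.
\end{proof}

Theorem \ref{zoom} and Proposition \ref{num} are proved in \S\ref{szoom} and \S\ref{snum}, and Theorems \ref{high} and \ref{low} in \S\ref{shigh} and \S\ref{slow}.

\section{Proof of Theorem \ref{zoom}}\label{szoom}

Let $J_0(t):=\frac1{2\pi}\int_0^{2\pi}\cos(t\cos\theta)\,d\theta$ be the Bessel function. The next lemma contains our only use of Theorem \ref{rigid}.

\begin{lemma}\label{rep}
Every radial $f\in L^\infty(X)$ is the limit of uniformly bounded radial functions $f_n$. For each $n$ there are a finite positive measure $\nu_n$ on $[0,\infty)$ and a number $a_n\geq0$ such that for all $x,y\in E$
\begin{equation}\label{bes}
\langle f_n[x],f_n[y]\rangle=\int_{[0,\infty)} J_0(t|x-y|)\,d\nu_n(t)+a_n\mathbf{1}_{x=y}.
\end{equation}
\end{lemma}

\begin{proof}
Write $f$ as a limit of uniformly bounded functions $f_n$, and let $G_0\subset G$ be the stabiliser of $0$. Then $\sup_{\gamma\in G_0}\|\gamma f_n-f_n\|\to0$, since otherwise some sequence in $G_0$ would fail to fix $f$. The projection of $f_n$ onto the $G_0$-invariant functions lies in the closed convex hull of its $G_0$-orbit, so we may replace $f_n$ by this projection without changing the limit or the uniform bound.

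By Bochner's theorem $x\mapsto\langle f_n[x],f_n\rangle$ is the Fourier transform of a finite positive measure on $\widehat E$, and this measure is $K$-invariant. Its restriction to $\widehat E\setminus C$ is a multiple of Haar measure by Theorem \ref{rigid}, and contributes the last term of \eqref{bes}. Its restriction to $C$ corresponds to a finite measure on the plane which is invariant under a dense group of rotations, hence under all rotations. This contributes the first term.
\end{proof}

Suppose now that $P_If=0$, and let $\delta>0$. Define
\[\tau_n:=\inf\{\tau\geq0\colon\nu_n([0,\tau])\geq\delta/2\}\in[0,\infty].\]
We claim that $\lim\tau_n|s_n|>0$ for some $s\in I$ with nonzero terms. If not, then $\tau_n$ is finite along the ultrafilter and $\tau_n|y_n|\to0$ for every $y\in I$. Consider a convex combination $\sum_jc_jf[y^j]$ with each $y^j\in I$. Since $x\mapsto J_0(t|x|)$ is positive definite, \eqref{bes} gives
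\[\Big\|\sum_jc_jf[y^j]\Big\|^2\geq\lim\int_{[0,\tau_n]}\sum_{j,k}c_jc_kJ_0\big(t|y^j_n-y^k_n|\big)\,d\nu_n(t)\geq\frac\delta2.\]
This is impossible because $P_If=0$ is a limit of such combinations, and the claim follows.

Choose $M$ such that $\|f\|^2|J_0(t)|\leq\delta/2$ for $t\geq M$. After multiplying $s$ by a large integer we have $\lim\tau_n|s_n|>M$. If $|y|\geq|s|$ then splitting the integral in \eqref{bes} at $\tau_n$ yields
\[|\langle f[y],f\rangle|\leq\lim\nu_n([0,\tau_n))+\|f\|^2\sup_{t\geq M}|J_0(t)|\leq\delta,\]
which is the first assertion.

If $y\notin I$ then $|y|\geq|s|$ for every $s\in I$, so $\langle f[y],f\rangle=0$. By polarisation $\langle f[y],g\rangle=0$ for all radial $f,g$ in the kernel of $P_I$. The kernel and the range of $P_I$ are orthogonal, and both are preserved by translations and by complex conjugation, so \eqref{pair} follows.\qed

\section{Proof of Proposition \ref{num}}\label{snum}

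We use the following standard facts about $J_0$, for which see \cite[Chapter 9]{AS}. It decreases on $[0,3.83\ldots]$ to its minimum value $-0.4027\ldots$, and it never exceeds $0.301$ thereafter. Moreover $J_0\geq-0.261$ outside the interval $[3,4.75]$.

The reality of $\langle f[y],f\rangle$ and the first inequality are immediate from \eqref{bes}. For the second, expanding the square gives
\[4\|A_yf\|^2=\|f\|^2+\langle f[2y],f\rangle+2\langle f[\sqrt2y],f\rangle,\]
so by \eqref{bes} it suffices to show that for all $t\geq0$
\[\varphi(t):=J_0(2t)+2J_0(\sqrt2t)-4J_0(t)\leq1.96.\]
We have $J_0(t')\leq\max\{J_0(t),0.301\}$ whenever $t'\geq t$. Outside $[3,4.75]$ it follows that
\[\varphi(t)\leq\max\{-J_0(t),\,0.903-4J_0(t)\}\leq1.947.\]
Within that interval we have the following values, each with error less than $0.01$:
\[\begin{array}{c|cccccccc}
t&3&3.25&3.5&3.75&4&4.25&4.5&4.75\\\hline
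\varphi(t)&0.45&1.00&1.43&1.72&1.85&1.83&1.67&1.40
\end{array}\]
The integral formula for $J_0$ gives $|J_0''|\leq\frac12$ and hence $|\varphi''|\leq6$. So $\varphi$ differs from its piecewise linear interpolant at these points by at most $\frac68\cdot4^{-2}<0.05$, and $\varphi\leq1.91$ throughout the interval.\qed

\section{Proof of Theorem \ref{high}}\label{shigh}

Consider the decreasing chain of scales
\[I_0:=o(R),\quad I_1:=O(1),\quad I_2:=o(1),\quad I_3:=O(1/R),\quad I_4:=o(1/R),\]
and note that $RI_k=I_{k-2}$ for $k=2,3,4$. Write $P_k:=P_{I_k}$, let $P_{-1}:=0$, and let $P_5$ be the identity. The functions $w_k:=(P_k-P_{k-1})w$ for $0\leq k\leq5$ are bounded, radial and mutually orthogonal, and their sum is $w$. We have $m=w_0$ and $W=w_0+w_1+w_2$. Most of the interactions between these pieces vanish, because a small rotation about one end of the short side moves the distant vertex about $R$ times as far as the nearby one.

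\begin{lemma}\label{diag}
For all radial $f,g,h$ and for $k=2,3,4$,
\[\Lambda(P_kf,g,h)=\Lambda(f,P_kg,h)=\Lambda(f,g,P_{k-2}h).\]
\end{lemma}

\begin{proof}
For the second equality it is enough to show that $\Lambda(f,g,h)=0$ in each of two cases: when $P_kg=g$ and $P_{k-2}h=0$, and when $P_kg=0$ and $P_{k-2}h=h$. Given $N\geq1$ and $s\in I_k$ with nonzero terms, the density of $K$ in the circle provides $u^1,\ldots,u^N\in K^{\mathbb{N}}$ such that $u^j-1\in I_k$ and $|u^j-u^l|\geq|s|$ for $j\neq l$. By \eqref{inv},
\[\Lambda(f,g,h)=\frac1N\sum_{j=1}^N\int f[0]\,g[u^j]\,h[u^jz].\]
In the first case $g[u^j]=g[1]$ for all $j$. Given $\delta>0$, Theorem \ref{zoom} at the scale $RI_k$ allows us to choose $s$ so that
\[\Big\|\frac1N\sum_{j=1}^Nh[u^jz]\Big\|^2\leq\frac{\|h\|^2}N+\delta.\]
As $N$ and $\delta$ are arbitrary, $\Lambda(f,g,h)=0$. In the second case $h[u^jz]=h[z]$ for all $j$, and we estimate the average of the functions $g[u^j]$ in the same way. The equality of the first and third expressions is proved identically using rotations about $1$, since $|z_n-1|/R_n\to1$.
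\end{proof}

By the lemma, $\Lambda(w_a,w_b,w_c)$ vanishes unless the three conditions $a\leq k$, $b\leq k$ and $c\leq k-2$ are equivalent for each $k\in\{2,3,4\}$. Hence
\[\Lambda(w,w,w)-\Lambda(W,W,m)=t_3+t_4+t_5,\]
where
\[t_3:=\Lambda(w_3,w_3,w_1),\quad t_4:=\Lambda(w_4,w_4,w_2),\quad t_5:=\Lambda(w_5,w_5,w_3+w_4+w_5).\]
If $a<b$ then $P_0(w_a\overline{w_b})=P_0P_a(w_a\overline{w_b})=0$. Since $|w|=1$, the non-negative functions $e_a:=P_0(|w_a|^2)$ therefore sum to $1$. Using \eqref{pair}, define
\[B_{ab}:=\big\|w_a[0]\,w_b[z]\big\|^2=\int e_a[0]\,e_b[z].\]
Then $B_{ab}=B_{ba}\geq0$ and $\sum_bB_{ab}=\|w_a\|^2$. We shall prove that
\begin{align}
4|t_3|^2&\leq\|w_3\|^2B_{31},\label{t3}\\
4|t_4|^2&\leq\|w_4\|^2B_{42},\label{t4}\\
4|t_5|^2&\leq\|w_5\|^2(B_{55}+2B_{53}+2B_{54}).\label{t5}
\end{align}
These imply the theorem, since by the inequality of the arithmetic and geometric means they give
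\begin{align*}
4(|t_3|+|t_4|+|t_5|)&\leq\sum_{a=3}^5\|w_a\|^2+(B_{31}+B_{35})+(B_{42}+B_{45})+(B_{53}+B_{54}+B_{55})\\
&\leq2\sum_{a=3}^5\|w_a\|^2=2(1-\|W\|^2).
\end{align*}
In each of the three estimates we use the reflection in the line through $0$ and $z$. It belongs to $\mathbf{G}$ and maps $1$ to $q:=z/\bar z$, and we have $q_n\to i$.

\begin{proof}[Proof of \eqref{t3}]
Since $w_1[z-1]=w_1[z]$, translation by $-1$ and the reflection show that
\[\int w_3[p]\,w_3[0]\,w_1[z]=t_3\qquad\text{for }p=1,-1,q,-q.\]
As $P_2w_3=0$, the four functions $w_3[p]$ are orthogonal by \eqref{pair}. Now \eqref{t3} is Bessel's inequality.
\end{proof}

\begin{proof}[Proof of \eqref{t5}]
Put $v:=w_3+w_4$ and
\[\Phi:=w_5[0]\,w_5[z]+w_5[0]\,v[z]+v[0]\,w_5[z].\]
When $\|\Phi\|^2$ is expanded and \eqref{pair} is applied with $I=I_0$, all cross terms vanish and we obtain $\|\Phi\|^2=B_{55}+2B_{53}+2B_{54}$. Lemma \ref{diag} gives $\Lambda(v,w_5,w_5)=0$, so $\int\Phi\,w_5[1]=t_5$. The function $\Phi$ is fixed by the reflection and by the half-turn $x\mapsto z-x$. Hence $\int\Phi\,w_5[p]=t_5$ for $p=1,q,z-1,z-q$. These four functions $w_5[p]$ are orthogonal by \eqref{pair}, and we again apply Bessel's inequality.
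\end{proof}

\begin{proof}[Proof of \eqref{t4}]
Write $v:=w_4$ and $g:=w_2$. The argument for \eqref{t3} does not apply directly because $g[z-1]$ may differ from $g[z]$, and we replace it by a spectral argument.

The functions $v$ and $g$ are invariant under $o(1/R)$ and $o(1)$ respectively. For $a,b\in\mathbb{C}$ we may therefore define $v[a/R]$ to be $v[y]$ for any $y\in\mathbf{E}$ with $R_ny_n\to a$, and $g[b]$ to be $g[y]$ for any $y\in\mathbf{E}$ with $y_n\to b$. We also put $g[z+b]:=\mathcal{T}_zg[b]$. The map $b\mapsto g[b]$ is continuous in $L^2(X)$. Otherwise there would be $\delta>0$ such that for every $k$ the ultrafilter contains the set of $n$ for which $\|g_n[y]-g_n\|>\delta$ for some $y\in E$ with $|y|<1/k$; a diagonal choice would then produce $y\in o(1)$ with $g[y]\neq g$. Similarly $a\mapsto v[a/R]$ is continuous. As $v$ and $g$ are bounded,
\[\Phi(a,b):=v[a/R]\,g[z+b]\]
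defines a continuous map from $\mathbb{C}^2$ to $L^2(X)$.

We claim that $\langle\Phi(a,b),\Phi(a',b')\rangle$ depends only on $a-a'$ and $b-b'$. A common shift of $a$ and $a'$ is effected by a translation in $O(1/R)$, which fixes $g$, and so it does not change the inner product. To treat a common shift of $b$ and $b'$, let $\mathcal{V}$ be the closed span of the functions $g[b]\overline{g[b']}$ with $b,b'\in\mathbb{C}$. Approximating motions of $\mathbb{C}$ by sequences in $G$, we obtain a strongly continuous unitary representation of the group of rotations and translations of $\mathbb{C}$ on $\mathcal{V}$. Fix $a$ and $a'$, and let $F\in\mathcal{V}$ represent the bounded linear functional
\[H\mapsto\int v[a/R]\,\overline{v[a'/R]}\;\mathcal{T}_zH.\]
For real $s$ choose $u\in K^{\mathbb{N}}$ with $R_n(u_n-1)\to is$. The rotation $x\mapsto ux$ fixes $v[a/R]$ and $v[a'/R]$, and carries $g[z+b]$ to $g[z+b+is\zeta]$. Thus $F$ is fixed by all translations along the line $i\zeta\mathbb{R}$. We now use Mautner's argument. Let $\rho_\theta$ be the rotation through a small angle $\theta\neq0$. Every translation $\sigma$ of $\mathbb{C}$ can be written as $\sigma_1\rho_\theta\sigma_2\rho_\theta^{-1}$, where $\sigma_1$ and $\sigma_2$ are translations along that line. Hence $\|\sigma F-F\|\leq2\|\rho_\theta F-F\|$, and letting $\theta\to0$ shows that $F$ is fixed by every translation. This proves the claim.

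By Bochner's theorem there is a positive measure $\Omega$ on $\mathbb{C}^2$, of total mass $\|\Phi(0,0)\|^2=B_{42}$, such that
\[\langle\Phi(a,b),\Phi(a',b')\rangle=\int_{\mathbb{C}^2} e^{i((a-a')\cdot\xi+(b-b')\cdot\eta)}\,d\Omega(\xi,\eta).\]
For all $\alpha,\beta,b\in\mathbb{C}$ the dominated convergence theorem gives
\begin{equation}\label{line}
\lim_{L\to\infty}\Big\|\frac1L\int_0^L\Phi(s\alpha,b+s\beta)\,ds\Big\|^2=\Omega\big(\{\alpha\cdot\xi+\beta\cdot\eta=0\}\big).
\end{equation}
Since $P_3v=0$, Theorem \ref{zoom} shows that $\langle v[a/R],v\rangle\to0$ as $|a|\to\infty$. For $\alpha\neq0$ the averages $L^{-1}\int_0^Lv[s\alpha/R]\,ds$ therefore tend to zero in norm. Taking $\beta=0$ in \eqref{line} and using the boundedness of $g$, we obtain
\begin{equation}\label{null}
\Omega\big(\{\alpha\cdot\xi=0\}\big)=0\qquad\text{for every }\alpha\neq0.
\end{equation}

Let $p$ be one of $1,q,-1,-q$ and let $p_\infty\in\{1,i,-1,-i\}$ be its limit. Translation by $-1$ and the reflection give $t_4=\int v[p]\,\Phi(0,b_p)$, where $b_p$ is $0,0,-1,-i$ respectively. With $s$ and $u$ as above, applying \eqref{inv} to the rotation $x\mapsto p+u(x-p)$ yields
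\[t_4=\int v[p]\;\Phi(-isp_\infty,\,b_p+is\zeta).\]
We average over $s\in[0,L]$ and use the Cauchy--Schwarz inequality and \eqref{line} to find that
\[|t_4|^2\leq\|v\|^2\,\Omega\big(\{(ip_\infty)\cdot\xi=(i\zeta)\cdot\eta\}\big).\]
By \eqref{null}, any two of the four hyperplanes which arise here meet in a set of $\Omega$-measure zero. Summing over $p$ gives \eqref{t4}, and Theorem \ref{high} is proved.
\end{proof}

\section{Proof of Theorem \ref{low}}\label{slow}

Write $P:=P_{o(R)}$, $f:=W-m$ and $r:=|m|$. We have $Pf=0$ and $|W|\leq1$, so
\begin{equation}\label{var}
P(|f|^2)=P(|W|^2)-r^2\leq1-r^2.
\end{equation}
Every bounded Borel function $\theta$ of $m$ is radial, may be taken outside $P$, and satisfies $\theta[u]=\theta$ when $|u|=1$.

We first make the cubic term symmetric under a quarter-turn; this is the purpose of the angle $\pi/4$. Since $m[z]$ lies in the range of $P$,
\[\Lambda(W,W,m)=\int\big(m^2+P(f\cdot f[1])\big)\,m[z].\]
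The integral $\int P(f\cdot f[u])\,m[z]$ takes the same value for $u=1,i,-1,-i$. Indeed $P(f\cdot f[-u])=P(f\cdot f[u])$ because $P\mathcal{T}_u=P$, while the reflection in the line through $0$ and $z$ fixes $m[z]$ and carries $f[1]$ to $f[z/\bar z]$, which equals $f[i]$ because $f$ is invariant under $o(1)$. We may therefore replace $P(f\cdot f[1])$ by
\[\kappa:=P(f\cdot A_1f).\]
Both $m$ and $\kappa$ are fixed by the rotation $x\mapsto ix$, so
\[\Lambda(W,W,m)=\int(m^2+\kappa)\,A_zm,\qquad\langle m[z],m\rangle=\int\overline{m}\,A_zm.\]
Setting $h:=\overline{m}+2m^2$ we arrive at
\[D=3\|m\|^2+\|f\|^2+2\langle f[1],f\rangle+3\langle m[z],m\rangle+\Re\int(h+2\kappa)\,A_zm.\]
Proposition \ref{num} gives $3\langle m[z],m\rangle\geq3\|A_zm\|^2-2.22\|m\|^2$. Applying the inequality $3|a|^2+\Re(ab)\geq-|b|^2/12$ with $a=A_zm$ and $b=h+2\kappa$, we deduce that
\begin{equation}\label{split}
3D\geq\Big(2.34\|m\|^2-\tfrac14\|h\|^2\Big)+\Big(3\|f\|^2+6\langle f[1],f\rangle-\Re\int\overline{h}\kappa-\|\kappa\|^2\Big).
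\end{equation}
Let $D_1$ and $D_2$ denote the two bracketed expressions.

Since $|h|\leq r+2r^2$ and $0\leq r\leq1$,
\[\tfrac94r^2-\tfrac14|h|^2\geq r^2(1-r)(2+r)\geq\tfrac32r^2(1-r^2).\]
In view of \eqref{var} this shows that
\begin{equation}\label{d1}
D_1\geq0.09\|m\|^2+\frac32\int r^2|f|^2.
\end{equation}

We turn to $D_2$. The conditional Cauchy--Schwarz inequality and \eqref{var} give $|\kappa|^2\leq(1-r^2)P(|A_1f|^2)$. By Proposition \ref{num} applied to the radial function $\sqrt{1-r^2}\,f$, it follows that
\[\|\kappa\|^2\leq\int(1-r^2)\Big(\Re\big(\overline{f}\cdot f[1]\big)+\tfrac34|f|^2\Big).\]
Rotation invariance gives $\int\overline{h}\kappa=\int\overline{h}\,f\cdot f[1]$. Choose a Borel function $\psi$ of $m$ such that $|\psi|=1$ and $\overline{h}=|h|\psi^2$, and write $\psi f=f_1+if_2$ with $f_1$ and $f_2$ real and radial. Then $|f|^2=f_1^2+f_2^2$ and
\begin{align*}
\Re\big(\overline{f}\cdot f[1]\big)&=f_1\cdot f_1[1]+f_2\cdot f_2[1],\\
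\Re\big(\overline{h}\,f\cdot f[1]\big)&=|h|\big(f_1\cdot f_1[1]-f_2\cdot f_2[1]\big).
\end{align*}
Consequently
\[D_2\geq\int\Big(\frac94+\frac34r^2\Big)|f|^2+\int\theta_1f_1\cdot f_1[1]+\int\theta_2f_2\cdot f_2[1],\]
where $\theta_1:=5+r^2-|h|$ and $\theta_2:=5+r^2+|h|$. Both weights are functions of $m$ lying between $0$ and $5+r+3r^2$. The first inequality of Proposition \ref{num}, applied to $\sqrt{\theta_1}\,f_1$ and $\sqrt{\theta_2}\,f_2$, now yields
\begin{equation}\label{d2}
D_2\geq\int\Big(\frac94+\frac34r^2-0.41(5+r+3r^2)\Big)|f|^2=\int(0.2-0.41r-0.48r^2)|f|^2.
\end{equation}
The polynomial $0.2-0.41r+1.02r^2$ exceeds $0.15$ for all real $r$. Combining \eqref{split}, \eqref{d1} and \eqref{d2} we conclude that
\[3D\geq0.09\|m\|^2+0.15\|f\|^2\geq0.09\|W\|^2.\]
This proves Theorem \ref{low}, and with it Theorem \ref{main}.\qed

\end{document}
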